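\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\CB}{\mathcal B}
\newcommand{\bu}{\mathbf u}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\nl}{\mathrm{nl}}

\title{\bfseries Zakharov system on closed three-dimensional manifolds\\ with finite energy or distributional density}
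\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Zakharov system on an arbitrary closed Riemannian manifold of dimension three. We prove local well-posedness, with unconditional uniqueness, in $H^1\times H^l\times H^{l-1}$ for $|l|<\frac12$. This range contains the energy space, which earlier results do not reach even on the flat torus, and its lower bound is optimal up to the endpoint. Small data of finite energy give global solutions, which are smooth if the data are. The proof rests on estimates for the Schr\"odinger equation with a time-dependent distributional potential, obtained on time intervals adapted to the frequency.
\end{abstract}

{\footnotesize\textbf{MSC 2020 --} 35Q55; 35A01; 35A02; 58J50}

\section{Introduction}

Let $M$ be a smooth, connected and closed Riemannian manifold of dimension three, with Laplace--Beltrami operator $\Delta$. The Zakharov system on $\R\times M$ is
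\begin{equation}\label{Z}
i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2 .
\end{equation}
It was introduced in \cite{Zak} to describe Langmuir waves in a plasma. The field $u$ is complex and the ion density $n$ is real. We measure $\bu=(u,n,\partial_tn)$ in
\[
\CE^l=H^1(M)\times H^l(M)\times H^{l-1}(M),
\]
the case $l=0$ being the energy space. There the density is only a square integrable potential, and for $l<0$ it is a distribution. In both cases it is driven by two derivatives of $|u|^2$. On a closed manifold the waves keep returning to the same places, so the smoothing effects of the Euclidean space are not available to recover these derivatives.

\smallskip

On $\R^3$, well-posedness in the energy space is due to Bourgain and Colliander \cite{BC}, see also Ginibre, Tsutsumi and Velo \cite{GTV}. Masmoudi and Nakanishi \cite{MN} showed that uniqueness holds there without any auxiliary space, and Bejenaru and Herr \cite{BH} reached densities of any regularity above the scaling exponent $l=-\frac12$. The periodic theory started on the circle with Bourgain \cite{Bourgain} and Takaoka \cite{Takaoka}. Kishimoto \cite{K13,K22} proved well-posedness and unconditional uniqueness in the energy space on $\mathbb T^2$, while his well-posedness theorem on $\mathbb T^3$ requires $l>\frac12$. Kinoshita, Nakamura and Sanwal \cite{KNS} lowered this threshold with a decoupling inequality on spherical shells, but their density must still have positive regularity. As far as we know, the Cauchy problem in the energy space has remained open on $\mathbb T^3$, and on every other closed three-manifold.

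These well-posedness results come from iterating the mild formulation
\begin{equation}\label{mild}
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-s)\Delta}\big(n(s)u(s)\big)\dd s .
\end{equation}
No iteration can work on a general manifold. On the round sphere, the second iterate is unbounded on $\CE^l$ for every $l<\frac12$, see Proposition \ref{PropSphere}.

\smallskip

We follow instead the way in which Debussche and Mouzard \cite{DM} treat a fixed distributional potential on the circle. They put the potential in the linear part of the equation. Once a non-resonant paraproduct has been removed, it acts as a perturbation of order less than one, so the flow can be compared with the free one on time intervals whose length depends on the frequency. Such a splitting of time originates in the works of Bahouri and Chemin \cite{BCh} and Tataru \cite{Tataru}. It was used on manifolds by Burq, G\'erard and Tzvetkov \cite{BGT}, and with a white noise potential by Mouzard and Zachhuber \cite{MZ}.

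In \eqref{Z} the potential moves, and it is one of the unknowns. However it moves at unit speed, so at frequency $N$ it is essentially frozen during a time $N^{-1}$. On such an interval $J$ we place it in $L^2_xL^\infty_t$, and we use
\[
\|e^{it\Delta}f\|_{L^4_x(M;L^2_t(J))}\lesssim N^{-\frac14}\|f\|_{L^2}
\]
for $f$ of frequency $N$. This is a form of Sogge's spectral cluster bound \cite{Sogge}, compare \cite{MSS}. The restriction to shells in \cite{KNS} exploits the same slowness of the density. As a result, a density in $H^{-\sigma}$ acts as a perturbation of order $\frac12+\sigma$, which is less than one precisely when $\sigma<\frac12$. We encode the splitting in short-time Bourgain spaces, in the spirit of \cite{KT,IKT}. In these spaces the paraproduct is controlled by its large modulation, and no change of unknown is needed. Summing over the intervals then gives an estimate without loss for the difference of two solutions in
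\[
\CF=L^2(M)\times H^{-\frac12}(M)\times H^{-\frac32}(M).
\]
We deduce that \eqref{Z} is locally well-posed in $\CE^l$ for all $|l|<\frac12$, with uniqueness among all solutions bounded in $\CE^l$. This is Theorem \ref{ThmLWP}. For $l<-\frac12$ we prove norm inflation on every $M$.

\smallskip

The system formally conserves the mass $\|u\|_{L^2}^2$. When $\partial_tn$ has mean zero, it also conserves the energy
\begin{equation}\label{energy}
E(\bu)=\int_M|\nabla u|^2+n|u|^2+\frac12n^2+\frac12|D^{-1}\partial_tn|^2,\qquad D=\sqrt{-\Delta}.
\end{equation}
For small data, the compactness method of Sulem and Sulem \cite{SS} turns these quantities into global weak solutions, but it says nothing about their uniqueness or regularity. We show that these solutions are unique, conserve the energy and keep the smoothness of their data. In particular, smooth data that are small in the energy space give global smooth solutions on any $M$. The endpoints $l=\pm\frac12$ and the long time behaviour of large solutions are not addressed here.

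\smallskip

Section \ref{SecLinear} treats the linear Schr\"odinger equation with a moving distributional potential. Section \ref{SecLocal} contains the stability estimate in $\CF$ and the local theory, which is built on Galerkin approximations. Section \ref{SecGlobal} gives the propagation of smoothness and the global solutions, and Section \ref{SecOptimal} the two negative results. The spectral estimates that we take from the literature are stated in Appendix \ref{App}.

\section{Schr\"odinger equation with a moving distributional potential}\label{SecLinear}

Let $\Lambda=(1-\Delta)^{\frac12}$. The letters $N,K,L$ denote dyadic numbers in $\{1,2,4,\dots\}$, and we set
\[
P_N=\one_{[N,2N)}(\Lambda),\qquad P_{\ge N}=\one_{[N,\infty)}(\Lambda),\qquad S_\nu=\one_{[1,\nu]}(\Lambda),\qquad S_\infty=\mathrm{Id}.
\]
In $L^pL^q$ the outer variable is time. The letter $I$ denotes a compact interval with $0<|I|\le1$. We fix $\sigma\in(0,\frac12)$ and put
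\[
\eps=\tfrac16\big(\tfrac12-\sigma\big),\qquad b=\tfrac12+\eps .
\]
Constants may depend on $M$ and $\sigma$, but never on $I$, on $\nu$ or on the frequencies.

Potentials are real-valued. They are measured in the norms
\[
\|m\|_{\CW^\alpha(I)}=\|m\|_{L^\infty(I;H^\alpha)}+\|\partial_tm\|_{L^\infty(I;H^{\alpha-1})},
\]
which express that they move at unit speed. The operator $\CL=i\partial_t+\Delta$ is self-adjoint on $L^2(\R\times M)$ and commutes with $\Lambda$, and we define
\[
\|f\|_{X^{s,\theta}}=\big\|\Lambda^s\langle\Lambda^{-1}\CL\rangle^\theta f\big\|_{L^2(\R\times M)} .
\]
At frequency $N$ the modulation is thus counted in units of $N$, which corresponds to cutting time into the intervals $J_k=[\frac kN,\frac{k+1}N]$. With the same intervals, let
\[
\|f\|_{Y_N}^2=\sum_{k\in\mathbb Z}\|f\|_{L^4_x(M;L^2_t(J_k))}^2 .
\]
Minkowski's inequality gives $\|f\|_{Y_N}\le\|f\|_{L^2L^4}$. The norms $Y_N$ and $Y_K$ are equivalent when $N$ and $K$ are comparable.

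\begin{lemma}\label{LemEmbed}
If $f=P_Nf$, then
\[
\|f\|_{L^\infty L^2}\lesssim N^{\frac12}\|f\|_{X^{0,b}},\qquad
\|f\|_{L^2L^\infty}\lesssim N\|f\|_{X^{0,b}},\qquad
\|f\|_{Y_N}\lesssim N^{\frac14}\|f\|_{X^{0,b}}.
\]
\end{lemma}

\begin{proof}
For such $f$ we may replace $\Lambda$ by $N$ in the norm. Write $f(t)=\frac1{2\pi}\int e^{it\tau}e^{it\Delta}g(\tau)\dd\tau$, where $g$ is the Fourier transform in time of $e^{-it\Delta}f$. Since $b>\frac12$, the Cauchy--Schwarz inequality gives
\[
\int_\R\|g(\tau)\|_{L^2}\dd\tau\lesssim N^{\frac12}\|f\|_{X^{0,b}}.
\]
This proves the first bound. With Proposition \ref{PropSpectral} iii), it also gives, for every $k$,
\begin{equation}\label{loc1}
\|f\|_{L^2(J_k;L^\infty)}\lesssim N\|f\|_{X^{0,b}}.
\end{equation}
Let $\widehat f$ be the Fourier transform of $f$ in time and $\Pi_j=\one_{[j,j+1)}(\Lambda)$. For $N\le j<2N$ we have $-\Delta=j^2+O(N)$ on the range of $\Pi_j$. Proposition \ref{PropSpectral} ii) and the Cauchy--Schwarz inequality in $j$ yield
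\[
\|\widehat f(\tau)\|_{L^4}\lesssim N^{\frac14}\Big(\sum_{N\le j<2N}\Big\langle\frac{\tau+j^2}N\Big\rangle^{-2b}\Big)^{\frac12}\Big\|\Big\langle\frac{\tau-\Delta}N\Big\rangle^b\widehat f(\tau)\Big\|_{L^2}.
\]
The numbers $j^2/N$ are $2$-separated, so the sum is bounded uniformly in $\tau$. By Plancherel's theorem in time and Minkowski's inequality,
\begin{equation}\label{loc2}
\|f\|_{L^4_x(M;L^2_t(\R))}\lesssim N^{\frac14}\|f\|_{X^{0,b}}.
\end{equation}
Finally, take $\phi\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$ and set $f_k=\phi(Nt-k)f$. The bound $\sum_k\|f_k\|_{X^{0,\theta}}^2\lesssim\|f\|_{X^{0,\theta}}^2$ is clear for $\theta=0$. It follows from the Leibniz rule for $\theta=1$, and by interpolation for $\theta=b$. We conclude by applying \eqref{loc1} and \eqref{loc2} to each $f_k$ and summing the squares.
\end{proof}

All the interactions in \eqref{Z} are governed by the trilinear form
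\[
\CT_I(m,f,g)=\int_I\int_Mm\,f\,\overline g .
\]
The next proposition is the central estimate of the paper. It has no logarithmic loss, in spite of the sharp cut-off in time.

\begin{proposition}\label{PropTri}
Let $\beta\in[0,2]$ and $s_1,s_2\in[-1,1]$. Suppose that $f=P_{N_1}f$ and $g=P_{N_2}g$, and set $N=\max(N_1,N_2)$ and $K=\min(N_1,N_2)$. Then
\[
|\CT_I(m,f,g)|\lesssim N^{\beta+\frac12-s_1-s_2}\Big(\frac KN\Big)^{\eps}\|m\|_{\CW^{-\beta}(I)}\|f\|_{X^{s_1,b}}\|g\|_{X^{s_2,b}}.
\]
The same bound holds with $1-b$ in place of $b$ in both norms, at the cost of a factor $N^{4\eps}$.
\end{proposition}

\begin{proof}
As $m$ is real, we may assume that $N_1=N$. We normalise $\|m\|_{\CW^{-\beta}(I)}=1$. Since $s_2\le1$, it is enough to treat $s_1=s_2=0$ with the constant
\[
\CB=N^{\beta+\frac12}(K/N)^{1+\eps}.
\]
By Proposition \ref{PropSpectral} iv), the part $(1-S_{C_0N})m$ contributes at most $CN^{-2}\|f\|_{L^2L^2}\|g\|_{L^2L^2}$, and $N^{-2}\le\CB$. We can therefore replace $\one_Im$ by $\mu=\one_IS_{C_0N}m$, which satisfies
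\begin{equation}\label{mu}
\|\mu\|_{L^\infty L^2}\lesssim N^\beta,\qquad \|\partial_t\mu\|_{L^\infty(I;L^2)}\lesssim N^{\beta+1}.
\end{equation}
Integrating $\partial_t\mu$ over $J_k\cap I$ shows that $\|\sup_{t\in J_k}|\mu(t)|\|_{L^2}\lesssim N^\beta$. H\"older's inequality on each $J_k\times M$, followed by a sum over $k$, gives for any functions $F$ and $G$
\begin{equation}\label{frozen}
\int_\R\int_M|\mu FG|\lesssim N^\beta\|F\|_{Y_N}\|G\|_{Y_N}.
\end{equation}
If $K\ge N/16$, the first estimate follows from \eqref{frozen} and Lemma \ref{LemEmbed}.

Assume now that $K\le N/32$ and $\|f\|_{X^{0,b}}=\|g\|_{X^{0,b}}=1$. Let $Q$ be the convolution in time with $N^2\eta(N^2t)$, where $\eta$ is a real Schwartz function with $\widehat\eta=1$ on $[-\frac1{16},\frac1{16}]$ and $\widehat\eta=0$ outside $[-\frac18,\frac18]$. It is bounded on every $L^pL^q$. We split
\[
\mu g=\mu\,(1-Q)g+(1-Q)\mu\cdot Qg+Q\mu\cdot Qg
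\]
and integrate the conjugate of each term against $f$.

The function $(1-Q)g$ has time frequencies $|\tau|\ge N^2/16$, while $-\Delta\le4K^2\le N^2/256$ on the range of $P_K$. Hence $\|(1-Q)g\|_{L^2L^2}\lesssim(K/N^2)^b$. By \eqref{frozen}, Lemma \ref{LemEmbed} and Bernstein's inequality, the first term contributes at most a constant times
\[
N^{\beta+\frac14}K^{\frac34}(K/N^2)^b=N^{\beta+1-b}(K/N)^{\frac34+b}\le\CB .
\]

For the second term, let $d(t)$ be the distance from $t$ to the endpoints of $I$. By \eqref{mu}, the norm $\|\mu(t)-\mu(t-s)\|_{L^2}$ is $O(N^{\beta+1}|s|)$ if $|s|<d(t)$, and $O(N^\beta)$ in any case. Therefore
\[
\|(1-Q)\mu(t)\|_{L^2}\lesssim N^{\beta-1}+N^\beta\langle N^2d(t)\rangle^{-2}.
\]
By Bernstein's inequality and Lemma \ref{LemEmbed}, the contribution is at most a constant times
\[
N^{\beta-1}K^{\frac32}\|f\|_{L^2L^2}\|g\|_{L^2L^2}+N^{\beta-2}K^{\frac32}\|f\|_{L^\infty L^2}\|g\|_{L^\infty L^2}
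\lesssim N^{\beta+\frac12}(K/N)^{\frac32}\le\CB .
\]

The third term has time frequencies $|\tau|\le N^2/4$, so $f$ can be replaced by its projection $f'$ on these frequencies. On the range of $P_N$ we have $-\Delta\ge N^2-1$, whence $\|f'\|_{L^2L^2}\lesssim N^{-b}$. By Lemma \ref{LemEmbed}, the contribution is at most
\[
\|Q\mu\|_{L^\infty L^2}\|Qg\|_{L^2L^\infty}\|f'\|_{L^2L^2}\lesssim N^{\beta-b}K\le N^{\beta-b}K^{1+\eps}=\CB .
\]
This proves the first estimate.

Bernstein's inequality alone bounds the form on $L^2L^2\times L^2L^2$ by $CN^\beta K^{\frac32}\le CN\CB$. Interpolating with the bound on $X^{0,b}\times X^{0,b}$, we obtain the constant $CN^{2\eps/b}\CB\le CN^{4\eps}\CB$ on $X^{0,1-b}\times X^{0,1-b}$.
\end{proof}

In particular, a potential in $\CW^{-\sigma}$ is a perturbation of order less than one.

\begin{corollary}\label{CorPot}
For $s\in[0,1]$ and $f\in X^{s,1-b}\cap L^2H^1$, we have
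\[
\|\one_Inf\|_{X^{s-1+\eps,b-1}}\lesssim\|n\|_{\CW^{-\sigma}(I)}\|f\|_{X^{s,1-b}}.
\]
\end{corollary}

\begin{proof}
We test against $g\in X^{1-s-\eps,1-b}$ with bounded spatial frequencies and decompose $f$ and $g$ dyadically. The second estimate of Proposition \ref{PropTri} applies with $\beta=\sigma$, $s_1=s$ and $s_2=1-s-\eps$. The power of $N$ is $\sigma-\frac12+5\eps=-\eps$, so the double sum converges.
\end{proof}

We now consider the linear equation
\begin{equation}\label{Lin}
\CL w=S_\nu(nw)+F\quad\text{on }I\times M,
\end{equation}
where $\nu\in[1,\infty]$, $w\in L^\infty(I;H^1)$, $n\in\CW^{-\sigma}(I)$ and $F\in L^\infty(I;H^{-1})$. The product $nw$ belongs to $L^\infty(I;H^{-1})$ by Proposition \ref{PropProduct}, so $w$ is weakly continuous in $H^1$. We extend $w$ to a function $\widetilde w$ on $\R$ by setting
\[
\widetilde w(t)=e^{-|t-t_*|\Lambda}e^{i(t-t_*)\Delta}w(t_*)\qquad\text{for }t\notin I,
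\]
where $t_*$ is the endpoint of $I$ closest to $t$. This extension commutes with spectral projectors. It has no jump, and $\CL\widetilde w=\pm i\Lambda\widetilde w$ outside $I$. For $s\le1$ we thus have
\begin{align}
\|\widetilde w\|_{L^2H^s}&\le|I|^{\frac12}\|w\|_{L^\infty(I;H^s)}+\|w\|_{L^\infty(I;H^{s-1/2})},\label{ext1}\\
\|\widetilde w\|_{X^{s,b}}&\le2\|\widetilde w\|_{L^2H^s}+\|\one_I\CL w\|_{X^{s-1,b-1}}.\label{ext2}
\end{align}
The second line comes from the identity $\|f\|_{X^{s,b}}^2=\|f\|_{X^{s,b-1}}^2+\|\CL f\|_{X^{s-1,b-1}}^2$.

\begin{theorem}\label{ThmLinear}
Let $w\in L^\infty(I;H^1)$ solve \eqref{Lin} with $\|n\|_{\CW^{-\sigma}(I)}\le R$. Then
\begin{equation}\label{lin0}
\|\widetilde w\|_{X^{0,b}}\le C_R\big(\|w\|_{L^\infty(I;L^2)}+\|F\|_{L^\infty(I;H^{-1})}\big).
\end{equation}
If moreover $F=0$, then for every $L\ge1$
\begin{equation}\label{lin1}
\|P_{\ge L}\widetilde w\|_{X^{1,b}}\le C_R\big(|I|^{\frac12}+L^{-\eps}\big)\|w\|_{L^\infty(I;H^1)}.
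\end{equation}
\end{theorem}

\begin{proof}
Since $\CL w\in L^\infty(I;H^{-1})$, the norm $\|\widetilde w\|_{X^{0,b}}$ is finite by \eqref{ext2}. Corollary \ref{CorPot} then gives
\[
\|\widetilde w\|_{X^{0,b}}\le2\|\widetilde w\|_{L^2L^2}+CR\|\widetilde w\|_{X^{0,1-b}}+\|F\|_{L^\infty(I;H^{-1})}.
\]
We have $\|\widetilde w\|_{X^{0,1-b}}\le\|\widetilde w\|_{L^2L^2}^\theta\|\widetilde w\|_{X^{0,b}}^{1-\theta}$ with $\theta=2\eps/b>0$. Young's inequality and \eqref{ext1} yield \eqref{lin0}.

Let $F=0$. For $s\in[0,1]$ and $s'=\min(1,s+\eps)$, the same two estimates give
\[
\|\widetilde w\|_{X^{s',b}}\le2\|\widetilde w\|_{L^2H^1}+CR\|\widetilde w\|_{X^{s,b}}.
\]
Starting from \eqref{lin0}, we reach $\|\widetilde w\|_{X^{1,b}}\le C_R\|w\|_{L^\infty(I;H^1)}$ in finitely many steps. Corollary \ref{CorPot} with $s=1$ now shows that
\[
\|P_{\ge L}(\one_Inw)\|_{X^{0,b-1}}\le C_RL^{-\eps}\|w\|_{L^\infty(I;H^1)}.
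\]
We obtain \eqref{lin1} by applying \eqref{ext1} and \eqref{ext2} to $P_{\ge L}w$.
\end{proof}

The nonlinear theory uses the two following consequences. The first one sits exactly at the critical exponent of Proposition \ref{PropTri}. Its small factor comes from \eqref{lin1}.

\begin{corollary}\label{CorForms}
Let $u$ solve \eqref{Lin} with $F=0$ and $\|u\|_{L^\infty(I;H^1)}+\|n\|_{\CW^{-\sigma}(I)}\le R$. Set $c=\eps/8$.
\begin{enumerate}
\item[i)] For every $w\in L^\infty(I;H^1)$ with $\CL w\in L^\infty(I;H^{-1})$,
\[
|\CT_I(m,u,w)|\le C_R|I|^c\|m\|_{\CW^{-1/2}(I)}\big(\|w\|_{L^\infty(I;L^2)}+\|\widetilde w\|_{X^{0,b}}\big).
\]
\item[ii)] For every $L\ge1$,
\[
\sum_{\max(N_1,N_2)>L}|\CT_I(m,P_{N_1}u,P_{N_2}u)|\le C_RL^{-\eps}\|m\|_{\CW^{-1-\sigma}(I)}.
\]
The sum over all pairs $(N_1,N_2)$ is at most $C_R|I|^c\|m\|_{\CW^{-1-\sigma}(I)}$.
\end{enumerate}
\end{corollary}

\begin{proof}
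We normalise the norm of $m$ to $1$. For i), choose $L$ with $L\le|I|^{-\frac18}<2L$. The form $\CT_I(m,u,w)$ is the sum of the terms $\CT_I(m,P_{N_1}u,P_{N_2}w)$, by Proposition \ref{PropProduct} and dominated convergence. The same proposition bounds each term by $CR|I|N_2\|w\|_{L^\infty(I;L^2)}$. The pairs with $N_1,N_2\le L^2$ therefore contribute at most $CR|I|L^3\|w\|_{L^\infty(I;L^2)}$.

For the other pairs we use Proposition \ref{PropTri} with $(\beta,s_1,s_2)=(\frac12,1,0)$, for which the power of $N$ vanishes. By Schur's test and \eqref{lin1}, the pairs with $N_1>L$ contribute at most
\[
C\|P_{\ge L}\widetilde u\|_{X^{1,b}}\|\widetilde w\|_{X^{0,b}}\le C_R\big(|I|^{\frac12}+L^{-\eps}\big)\|\widetilde w\|_{X^{0,b}}.
\]
The remaining pairs satisfy $N_1\le L$ and $N_2>L^2$, and the sum of $(N_1/N_2)^\eps$ over them is $O(L^{-\eps})$. This proves i).

For ii), we take $(\beta,s_1,s_2)=(1+\sigma,1,1)$. The power of $N$ is $\sigma-\frac12=-6\eps$, which gives the first bound. As $H^2$ is an algebra, the pairs with $N_1,N_2\le L$ contribute at most $CR^2|I|L^2$. The same choice of $L$ as above gives the second bound.
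\end{proof}

\section{Uniqueness and local well-posedness}\label{SecLocal}

From now on $|l|<\frac12$, and we fix $\sigma\in(|l|,\frac12)$ and $a=\frac34+\frac\sigma2<1$. We treat \eqref{Z} together with its truncations
\begin{equation}\label{Znu}
\CL u=S_\nu(nu),\qquad \partial_t^2n-\Delta n=\Delta S_\nu|u|^2,\qquad \bu=S_\nu\bu,
\end{equation}
where $\nu=\infty$ is the original system. A \emph{solution} on an interval is a distributional solution with $n$ real and $\bu\in L^\infty\CE^l$. No other condition is imposed.

By Proposition \ref{PropProduct}, a solution satisfies $\partial_tu\in L^\infty H^{-1}$ and $\partial_t^2n\in L^\infty H^{l-2}$. Hence $\bu$ is weakly continuous in $\CE^l$ and the mass is conserved. If $\|\bu\|_{L^\infty(I;\CE^l)}\le B$, we also have
\begin{equation}\label{basic}
\|n\|_{\CW^{-\sigma}(I)}+\|\partial_tn\|_{\CW^{-1-\sigma}(I)}\le C_B,\qquad \|u(t)-u(s)\|_{H^a}\le C_B|t-s|^{\frac{1-a}2},
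\end{equation}
so Corollary \ref{CorForms} applies to $u$. For $\nu<\infty$, the system \eqref{Znu} is an ordinary differential equation. Its solutions are global, since the mass is conserved and $n$ then solves a linear equation with bounded forcing.

We write $n=n^\lin+n^\nl$, where $n^\lin$ is the free wave with the same data at time $0$ and
\[
n^\nl=\mathcal D|u|^2,\qquad \mathcal D\rho(t)=-\int_0^tD\sin\big((t-s)D\big)S_\nu\rho(s)\dd s .
\]
Pairing $\mathcal D\rho(t)$ or its time derivative with a smooth real function amounts to pairing $\rho$ with a free wave. For real $\rho$ and $t\le1$, duality thus gives
\begin{equation}\label{duality}
\|(\mathcal D\rho,\partial_t\mathcal D\rho)(t)\|_{H^r\times H^{r-1}}\lesssim\sup\Big\{\Big|\int_0^t\!\int_Mm\rho\Big|\ ;\ m\text{ smooth},\ \|m\|_{\CW^{-1-r}([0,t])}\le1\Big\}.
\end{equation}

\begin{theorem}\label{ThmStab}
Let $\bu$ and $\bu'$ be two solutions of \eqref{Znu} on $[0,T]$, bounded by $B$ in $\CE^l$. Then
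\[
\|\bu(t)-\bu'(t)\|_{\CF}\le Ce^{C_Bt}\|\bu(0)-\bu'(0)\|_{\CF}\qquad\text{for }t\in[0,T].
\]
In particular, a solution is determined by its initial data.
\end{theorem}

\begin{proof}
By iteration, it is enough to prove the bound without the exponential factor when $T\le1$ is small in terms of $B$. Let $w=u-u'$, $m=n-n'$ and $Z=\sup_{[0,T]}\|\bu-\bu'\|_\CF$. Then $\|m\|_{\CW^{-1/2}([0,T])}\lesssim Z$ and
\[
\CL w=S_\nu(nw)+S_\nu(mu'),\qquad \|mu'\|_{L^\infty H^{-1}}\lesssim BZ .
\]
Fix $t\in(0,T]$ and take $I=[0,t]$. Theorem \ref{ThmLinear} gives $\|\widetilde w\|_{X^{0,b}}\le C_BZ$.

Since $w\in L^\infty H^1$ and $\partial_tw\in L^\infty H^{-1}$, we can differentiate $\|w\|_{L^2}^2$. The term $nw$ drops out because $n$ is real. Corollary \ref{CorForms} i) gives
\[
\|w(t)\|_{L^2}^2=\|w(0)\|_{L^2}^2+2\operatorname{Im}\CT_I(m,u',w)\le\|w(0)\|_{L^2}^2+C_BT^cZ^2.
\]
For the density, we write $|u|^2-|u'|^2=\operatorname{Re}\big((u+u')\overline w\big)$. We use \eqref{duality} with $r=-\frac12$, and Corollary \ref{CorForms} i) for each of $u$ and $u'$. This yields
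\[
\|(m,\partial_tm)(t)\|_{H^{-1/2}\times H^{-3/2}}\le C\|(m,\partial_tm)(0)\|_{H^{-1/2}\times H^{-3/2}}+C_BT^cZ.
\]
Altogether $Z^2\le C\|\bu(0)-\bu'(0)\|_\CF^2+C_BT^cZ^2$, and the last term is absorbed for small $T$.
\end{proof}

The energy \eqref{energy} is infinite when $l<0$. We use instead the quadratic form of the operator $-\Delta+n(t)$ and the work done by the moving potential, namely
\[
h(t)=\|\nabla u(t)\|_{L^2}^2+\int_Mn(t)|u(t)|^2,\qquad \Theta(t)=\sum_{N_1,N_2}\CT_{[0,t]}(\partial_tn,P_{N_1}u,P_{N_2}u).
\]
Proposition \ref{PropProduct} gives
\begin{equation}\label{form}
\Big|\int_Mn|u|^2\Big|\lesssim\|n\|_{H^{-\sigma}}\|u\|_{H^a}^2 .
\end{equation}
Consider a solution bounded by $B$ on $[0,T]$, with $T\le1$. By \eqref{basic} and Corollary \ref{CorForms} ii), the series defining $\Theta$ converges uniformly, and its sum is real and continuous. The same corollary and \eqref{duality} with $r=\sigma$ give
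\begin{equation}\label{smoothing}
\|(n^\nl,\partial_tn^\nl)(t)\|_{H^\sigma\times H^{\sigma-1}}+|\Theta(t)|\le C_BT^c\qquad\text{for }t\in[0,T].
\end{equation}
When $\nu<\infty$, a direct computation gives $h'=\int_M\partial_tn\,|u|^2$, that is
\begin{equation}\label{work}
h(t)=h(0)+\Theta(t).
\end{equation}

\begin{proposition}\label{PropApriori}
For every $R>0$ there exist $T(R)\in(0,1]$ and $B(R)$ with the following property. For any $\nu<\infty$, a solution of \eqref{Znu} with $\|\bu(0)\|_{\CE^l}\le R$ is bounded by $B(R)$ in $\CE^l$ on $[0,T(R)]$.
\end{proposition}

\begin{proof}
Let $B$ be given. Choose $T\le1$ so small that the right-hand side of \eqref{smoothing} and the quantity $C_BT^{\frac{1-a}2}$ from \eqref{basic} are at most $1$. Suppose that $\|\bu\|_{\CE^l}\le B$ on $[0,t]$ for some $t\le T$. Then
\[
\|(n,\partial_tn)(t)\|_{H^l\times H^{l-1}}+\|u(t)\|_{H^a}\le C(1+R).
\]
By \eqref{form} and \eqref{work}, it follows that $\|\nabla u(t)\|_{L^2}^2\le C(1+R)^3$. Hence $\|\bu(t)\|_{\CE^l}\le C_1(1+R)^2$, with a constant $C_1\ge1$ independent of $B$. We take $B=2C_1(1+R)^2$ and conclude by continuity in $t$.
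\end{proof}

\begin{lemma}\label{LemLimit}
Let $T\le1$ and let $\bu^k$ be solutions of \eqref{Znu} on $[0,T]$ with $\nu=\nu_k\to\infty$, the value $\nu_k=\infty$ being allowed. Assume that they are bounded in $L^\infty\CE^l$ and that $\bu^k(0)\to\bu_0$ in $\CE^l$. Then $\bu^k$ converges in $C([0,T];H^a\times H^l\times H^{l-1})$ to a solution $\bu$ of \eqref{Z} with data $\bu_0$, and $\Theta^k\to\Theta$ uniformly.
\end{lemma}

\begin{proof}
The sequence $u^k$ is bounded in $L^\infty H^1$ and its time derivative is bounded in $L^\infty H^{-1}$. It is therefore precompact in $C([0,T];H^a)$. The free parts of $(n^k,\partial_tn^k)$ converge in $C([0,T];H^l\times H^{l-1})$. The nonlinear parts are precompact in this space, since they are bounded in $H^\sigma\times H^{\sigma-1}$ by \eqref{smoothing} and uniformly Lipschitz in time in a weaker norm.

By Proposition \ref{PropProduct}, these convergences suffice to pass to the limit in \eqref{Znu}. Every limit point is thus a solution of \eqref{Z} with data $\bu_0$, and there is only one by Theorem \ref{ThmStab}. Finally, each term of the series $\Theta^k$ converges uniformly in $t$, and the tails are uniformly small by Corollary \ref{CorForms} ii).
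\end{proof}

We can now prove our main result.

\begin{theorem}\label{ThmLWP}
Let $M$ be a closed Riemannian manifold of dimension three and let $|l|<\frac12$. For every $R>0$ there exists $T>0$ such that, for any data with $\|\bu_0\|_{\CE^l}\le R$, the system \eqref{Z} has a solution
\[
\bu\in C([-T,T];\CE^l),\qquad \bu(0)=\bu_0 .
\]
It is the only solution with these data in $L^\infty([-T,T];\CE^l)$. The map $\bu_0\mapsto\bu$ is continuous from the ball of radius $R$ of $\CE^l$ to $C([-T,T];\CE^l)$, and Lipschitz for the norms of $\CF$ and $C([-T,T];\CF)$. The solutions of \eqref{Znu} with data $S_\nu\bu_0$ converge to $\bu$ in $C([-T,T];\CE^l)$ as $\nu\to\infty$.
\end{theorem}

\begin{proof}
The system is invariant under $(u,n)(t)\mapsto(\overline u,n)(-t)$, so we only consider positive times. Let $T=T(R)$ and $B=B(R)$. Proposition \ref{PropApriori} and Lemma \ref{LemLimit} show that the truncated solutions converge to a solution $\bu$ bounded by $B$. Uniqueness and the Lipschitz bound are given by Theorem \ref{ThmStab}.

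We claim that \eqref{work} holds for $\bu$. Passing to the limit in \eqref{work}, with \eqref{form} and the weak lower semicontinuity of $\|\nabla u\|_{L^2}$, we get $h(t)\le h(0)+\Theta(t)$. Let $0\le t_1<t_2\le T$ with $t_2-t_1\le T(B)$. By uniqueness, the solution restarted at $t_1$ is again the limit of its truncations. Hence
\[
h(t_2)-h(t_1)\le\Theta(t_2)-\Theta(t_1).
\]
The same argument applies to the reversed solution $(\overline u,n)(t_2-t)$. As $\partial_tn$ changes sign, it gives the opposite inequality, and the claim follows.

The function $\Theta$ is continuous, and so is $\int_Mn|u|^2$ by \eqref{form} and Lemma \ref{LemLimit}. Thus $t\mapsto\|u(t)\|_{H^1}$ is continuous. Together with weak continuity, this gives $\bu\in C([0,T];\CE^l)$.

Finally, let $\bu^k$ be either a sequence of truncations of $\bu$, or a sequence of solutions whose data converge to $\bu_0$ in the ball. All of them satisfy \eqref{work}. Lemma \ref{LemLimit} and \eqref{form} then show that $\|u^k(t)\|_{H^1}\to\|u(t)\|_{H^1}$ uniformly in $t$. If $t_k\to t$, the sequence $u^k(t_k)$ converges weakly to $u(t)$ in $H^1$ with convergence of the norms, hence strongly. So $u^k\to u$ in $C([0,T];H^1)$. The two other components are covered by Lemma \ref{LemLimit}.
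\end{proof}

Since $T$ depends only on $R$, each solution extends to a maximal interval. Its norm in $\CE^l$ tends to infinity at any finite endpoint of this interval.

\begin{remark}
The theorem also holds on every closed surface $\Sigma$. Indeed, on $M=\Sigma\times\mathbb S^1$, uniqueness forces the solution to be independent of the last variable whenever the data are.
\end{remark}

\section{Conservation of energy and global well-posedness}\label{SecGlobal}

Theorem \ref{ThmStab} has no loss, so it can be applied to a solution and its translates in time. This is the first step in the propagation of regularity. The later steps trade two space derivatives of $u$ for one time derivative, as in the work of Ozawa and Tsutsumi \cite{OT}.

\begin{proposition}\label{PropSmooth}
Let $|l|<\frac12$. If $\bu_0$ is smooth, then $\bu$ is smooth on its whole maximal interval of existence in $\CE^l$.
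\end{proposition}

\begin{proof}
The local time $T$ depends only on the norm in $\CE^l$. It therefore suffices to bound all Sobolev norms of the truncated solutions on $[0,T]$, uniformly in $\nu$. Here the constants may depend on $\bu_0$, and subscripts denote time derivatives.

Apply Theorem \ref{ThmStab} to $\bu(\cdot+\theta)$ and $\bu$, divide by $\theta$ and let $\theta\to0$. This gives $\|\bu_t(t)\|_\CF\lesssim\|\bu_t(0)\|_\CF\lesssim1$, so $u_t$ is bounded in $L^2$. By \eqref{smoothing}, $n$ is bounded in $L^2$ too. The first equation then yields
\[
\|u\|_{H^2}\lesssim1+\|u\|_{L^\infty}\lesssim1+\|u\|_{H^2}^{1/2},
\]
so $u$ is bounded in $H^2$. The wave equation now bounds $(n,n_t)$ in $H^1\times L^2$.

Next, set $y=1+\|u_{tt}\|_{L^2}+\|n\|_{H^3}+\|n_t\|_{H^2}$. The equation for $u_t$ gives
\[
\|u_t\|_{H^2}\lesssim y+\|n\|_{L^6}\|u_t\|_{L^3}+\|n_t\|_{L^2}\|u\|_{L^\infty}\lesssim y+\|u_t\|_{H^2}^{1/4}.
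\]
Hence $\|u_t\|_{H^2}\lesssim y$, and the equation for $u$ gives $\|u\|_{H^4}\lesssim y$. We also have $\|n_{tt}\|_{L^2}\lesssim y$. In the equation
\[
\CL u_{tt}=S_\nu\big(nu_{tt}+2n_tu_t+n_{tt}u\big),
\]
the first term does not change the $L^2$ norm of $u_{tt}$, and the other two are $O(y)$ in $L^2$. Moreover $\|\Delta|u|^2\|_{H^2}\lesssim\|u\|_{L^\infty}\|u\|_{H^4}\lesssim y$. Therefore $y(t)\lesssim1+\int_0^ty$. By Gronwall's lemma, $\bu$ is bounded in $H^4\times H^3\times H^2$.

Assume finally that $\bu$ is bounded in $H^k\times H^{k-1}\times H^{k-2}$ for some $k\ge4$, and set
\[
y=1+\|u_t\|_{H^{k-1}}+\|n\|_{H^k}+\|n_t\|_{H^{k-1}}.
\]
Since $H^{k-1}$ is an algebra, we have $\|u\|_{H^{k+1}}\lesssim y$ and $\|nu_t+n_tu\|_{H^{k-1}}\lesssim y$. The tame product estimate gives $\|\Delta|u|^2\|_{H^{k-1}}\lesssim y$. Gronwall's lemma bounds $y$, which completes the induction on $k$.
\end{proof}

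\begin{theorem}\label{ThmGWP}
Solutions in $\CE^0$ for which $\partial_tn(0)$ has mean zero conserve the energy \eqref{energy}. There exists $c_M>0$ such that any $\bu_0\in\CE^0$ with
\[
\|u_0\|_{L^2}\,\|\bu_0\|_{\CE^0}\le c_M
\]
gives a unique global solution $\bu\in C(\R;\CE^0)$. It satisfies $\sup_{t\in\R}\|u(t)\|_{H^1}\lesssim\|\bu_0\|_{\CE^0}$, and it is smooth if $\bu_0$ is smooth.
\end{theorem}

\begin{proof}
The mean of $\partial_tn$ is constant in time. When it vanishes, the truncated solutions satisfy
\[
\frac{\mathrm d}{\mathrm dt}\,\frac12\big(\|n\|_{L^2}^2+\|D^{-1}\partial_tn\|_{L^2}^2\big)=-\int_M\partial_tn\,|u|^2=-h'(t),
\]
so they conserve $E$. They converge strongly by Theorem \ref{ThmLWP}, hence $\bu$ conserves $E$ as well.

If the mean of $\partial_tn$ is $\alpha$, the pair $(e^{i\alpha t^2/2}u,\,n-\alpha t)$ is again a solution, and its data are not larger. We may thus assume that $\alpha=0$. Let $R=\|\bu_0\|_{\CE^0}$, let $\kappa=\|u_0\|_{L^2}$ and set
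\[
y=\|u\|_{H^1}^2+\tfrac14\|n\|_{L^2}^2+\tfrac12\|D^{-1}\partial_tn\|_{L^2}^2 .
\]
We have $\big|\int_Mn|u|^2\big|\le\frac14\|n\|_{L^2}^2+\|u\|_{L^4}^4$, and $\|u\|_{L^4}^4\lesssim\kappa\|u\|_{H^1}^3$ by the Gagliardo--Nirenberg inequality. If $\kappa R\le1$, the two conservation laws give constants $C_1,C_2$ such that
\[
y(0)\le C_1R^2,\qquad y(t)\le C_1R^2+C_2\kappa\,y(t)^{\frac32}.
\]
For $\kappa R$ small enough, continuity implies that $y\le2C_1R^2$ on the maximal interval. This interval is therefore $\R$. Smoothness follows from Proposition \ref{PropSmooth}.
\end{proof}

\section{Optimality of the regularity}\label{SecOptimal}

The lower bound on $l$ in Theorem \ref{ThmLWP} cannot be improved on any manifold, except possibly at the endpoint. Below it, a concentrated density of small norm makes the phase of $u$ oscillate before any dispersion takes place.

\begin{proposition}\label{PropInflation}
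Let $l<-\frac12$. For every $\delta\in(0,1)$ there is a smooth solution of \eqref{Z} on an interval $[0,t_1]$, with $t_1\le\delta$, such that $\|\bu(0)\|_{\CE^l}\lesssim\delta$ and $\|u(t_1)\|_{H^1}>\delta^{-1}$.
\end{proposition}

\begin{proof}
We may assume that $l>-\frac32$. Fix a chart and a nonzero real function $\chi\in C_c^\infty(\R^3)$. For large parameters $\theta,A,N$, to be chosen in this order, take
\[
u_0=\delta N^{\frac12}\chi(Nx),\qquad n_0=AN^2\chi(Nx),\qquad \partial_tn(0)=0,\qquad t_*=\frac\theta{AN^2}.
\]
Then $\|u_0\|_{H^1}\lesssim\delta$ and $\|n_0\|_{H^{1/2}}\lesssim AN$. The dual Sobolev embedding gives $\|n_0\|_{H^l}\lesssim AN^{l+\frac12}$. Once $\theta$ and $A$ are fixed, we therefore have $\|n_0\|_{H^l}\le\delta$ and $t_*\le\delta$ for large $N$.

Let $U=e^{-itn_0}u_0$. For $t\le t_*$ we have $\|U\|_{H^1}\le C_\theta$ and $\|\Delta U\|_{L^2}\le C_\theta N$. Since $u_0$ and $n_0$ are real,
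\[
\|\nabla U(t_*)\|_{L^2}\ge t_*\|u_0\nabla n_0\|_{L^2}\gtrsim\delta\theta .
\]
We fix $\theta$ so that this norm is at least $2\delta^{-1}$.

Suppose, for a contradiction, that $\|u(t)\|_{H^1}\le\delta^{-1}$ as long as $t\le t_*$ and the solution exists. The conservation of energy then bounds $\bu$ in $\CE^0$, so the smooth solution exists on $[0,t_*]$. On this interval, Duhamel's formula and Proposition \ref{PropProduct} give
\[
\|n(t)-n_0\|_{H^{-1/2}}\lesssim t\big(\|n_0\|_{H^{1/2}}+\delta^{-2}\big)\le C_{\delta,\theta}.
\]
The difference $w=u-U$ vanishes at $t=0$ and solves $\CL w=nw+(n-n_0)U-\Delta U$. The last two terms are bounded in $H^{-1}$ and $w$ is bounded in $H^1$, with constants depending only on $\delta$ and $\theta$. Hence $\|w(t_*)\|_{L^2}^2\le C_{\delta,\theta}\,t_*$. At time $t_*$ we obtain
\[
\|\nabla U\|_{L^2}^2=\langle\nabla u,\nabla U\rangle+\langle w,\Delta U\rangle\le\tfrac12\|\nabla U\|_{L^2}^2+C_{\delta,\theta}A^{-\frac12}.
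\]
This is false for $A$ large.
\end{proof}

On the sphere, no part of the range of Theorem \ref{ThmLWP} can be obtained from a contraction argument for \eqref{mild}, since such an argument would give a smooth flow.

\begin{proposition}\label{PropSphere}
Let $M=\mathbb S^3$, $|l|<\frac12$ and $t\in(0,1]$. The map $\bu_0\mapsto u(\cdot)$ is not of class $C^2$ from any neighbourhood of $0$ in $\CE^l$ to $C([0,t];H^1)$.
\end{proposition}

\begin{proof}
Suppose that it is. Replace $\bu_0$ by $\lambda\bu_0$ and expand \eqref{mild} to second order in $\lambda$. We have $n^\nl=O(\lambda^2)$ in $H^{-1/2}$, so the coefficient of $\lambda^2$ is
\[
u^{(2)}(t)=-i\int_0^te^{i(t-s)\Delta}\big(n^\lin(s)\,e^{is\Delta}u_0\big)\dd s .
\]
This expression is bilinear in $u_0$ and $n^\lin$. The assumption therefore implies
\begin{equation}\label{C2}
\|u^{(2)}(t)\|_{H^1}\lesssim\|u_0\|_{H^1}\|(n^\lin,\partial_tn^\lin)(0)\|_{H^l\times H^{l-1}}.
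\end{equation}
View $\mathbb S^3$ as the unit sphere of $\mathbb C^2$ with its normalised measure, and let $z$ be the first coordinate. Then $-\Delta z^k=k(k+2)z^k$ and $\|z^k\|_{L^2}^2=(k+1)^{-1}$. Take
\[
u_0=z^k,\qquad n^\lin(s)=\operatorname{Re}\big(e^{-i\omega s}\,\overline z^{\,2k+1}\big),\qquad \omega=\sqrt{(2k+1)(2k+3)}.
\]
The right-hand side of \eqref{C2} is of order $k^l$. On the other hand $1<2k+3-\omega<2$, so
\[
\big|\langle u^{(2)}(t),\overline z^{\,k+1}\rangle\big|=\frac1{4k+4}\Big|\int_0^te^{i(2k+3-\omega)s}\dd s\Big|\ge\frac t{8k+8}.
\]
Hence $\|u^{(2)}(t)\|_{H^1}\gtrsim tk^{\frac12}$, which contradicts \eqref{C2} as $k\to\infty$.
\end{proof}

\appendix
\section{Products and spectral estimates}\label{App}

This appendix lists the known results used above. They hold on any closed Riemannian manifold of dimension three. The first statement consists of the usual Sobolev product laws, which reduce to the Euclidean ones in local coordinates.

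\begin{proposition}\label{PropProduct}
For $0\le\sigma\le\frac12$ and $a=\frac34+\frac\sigma2$, we have $\|fg\|_{H^\sigma}\lesssim\|f\|_{H^a}\|g\|_{H^a}$. In particular
\[
\|fg\|_{H^{1/2}}\lesssim\|f\|_{H^1}\|g\|_{H^1}\qquad\text{and}\qquad\|mf\|_{H^{-1}}\lesssim\|m\|_{H^{-1/2}}\|f\|_{H^1}.
\]
For every integer $k\ge2$, the space $H^k$ is an algebra and $\|fg\|_{H^k}\lesssim\|f\|_{L^\infty}\|g\|_{H^k}+\|f\|_{H^k}\|g\|_{L^\infty}$.
\end{proposition}

\begin{proposition}\label{PropSpectral}
The following estimates hold.
\begin{enumerate}
\item[i)] (Bernstein's inequality) $\|P_Nf\|_{L^4}\lesssim N^{\frac34}\|f\|_{L^2}$ and $\|P_Nf\|_{L^\infty}\lesssim N^{\frac32}\|f\|_{L^2}$.
\item[ii)] For every integer $j\ge1$, $\|\one_{[j,j+1)}(\Lambda)f\|_{L^4}\lesssim j^{\frac14}\|f\|_{L^2}$.
\item[iii)] For every interval $J$ of length $N^{-1}$, $\|e^{it\Delta}P_Nf\|_{L^2(J;L^\infty)}\lesssim N^{\frac12}\|f\|_{L^2}$.
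\item[iv)] There exists $C_0\ge2$ such that, if $f=S_{2N}f$ and $g=S_{2N}g$, then
\[
\|(1-S_{C_0N})(fg)\|_{H^2}\lesssim N^{-2}\|f\|_{L^2}\|g\|_{L^2}.
\]
\end{enumerate}
\end{proposition}

Point i) follows from the Sobolev and Gagliardo--Nirenberg inequalities. Point ii) is Sogge's theorem \cite{Sogge} at the critical exponent, which is $4$ in dimension three.

Point iii) comes from the dispersive estimate of \cite[Lemma 2.5]{BGT}. For $\varphi\in C_c^\infty(\R)$ there is $\alpha>0$ such that the kernel of $e^{it\Delta}\varphi(N^{-2}\Delta)$ is $O(\min(N^3,|t|^{-3/2}))$ for $|t|\le\alpha N^{-1}$. This majorant has integral $O(N)$ in time, and one concludes by the $TT^*$ argument and Young's inequality.

For point iv), there is a constant $C$ such that normalised eigenfunctions with frequencies $\lambda_3\ge C(\lambda_1+\lambda_2)$ satisfy $|\int_Me_1e_2e_3|\le C_k\lambda_3^{-k}$ for every $k$, see \cite[Lemma 2.6]{BGT2} and \cite{Wyman}. Summing this bound with Weyl's law gives the stated estimate.

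\end{document}
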